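\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\uP}{\underline{\Pi}}
\newcommand{\uS}{\underline{\Sigma}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pl}{Pl}

\title{Non-vanishing of twisted triple product $p$-adic $L$-functions for finite slope families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

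\begin{abstract}
Kazi and Loeffler attached a two-variable $p$-adic $L$-function to a finite slope family of Hilbert modular forms over a real quadratic field and a Coleman family of elliptic modular forms. It interpolates only central values. We prove that it is not identically zero when the local root numbers allow this, for families of positive slope and trivial character whose residual representations satisfy the hypotheses of the ghost theorem. This is Greenberg's generic non-vanishing conjecture for these families of degree 8 $L$-functions. The main step, proved using Ratner's theorem, is that any two sets of Hilbert and elliptic newforms of positive density, with the correct local signs, contain a pair with non-zero central value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks whether the twisted triple product $p$-adic $L$-function over a real quadratic field $F$ can vanish identically.

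\subsubsection*{Finite slope families}
Let $p=\pp_1\pp_2$ be split in $F$. Let $\uP$ be a family of Hilbert eigenforms of finite slope at $\pp_1$ and weight $(k_1+2a,k_2)$, with $k_2$ fixed, and let $\uS$ be a Coleman family of weight $\ell_0+2b$. Kazi and Loeffler \cite{KL} construct two $p$-adic $L$-functions from these data. The Asai function interpolates values of a convergent Euler product, so it is non-zero. The twisted triple product function $\cl L_p(\uP\times\uS)$ interpolates only square roots of the central values $L(\Pi[a]\times\Sigma[b],\frac12)$, and nothing in its construction prevents it from being zero. Greenberg's conjecture \cite{Gr}, in its usual extension to self-dual families, predicts that this does not happen unless a root number forces it.

We prove this prediction when both slopes are \emph{positive}. We assume that $p\geqslant11$, that the central characters are trivial, and that the residual representations are absolutely irreducible, and are reducible and generic at $\pp_1$ and $p$ respectively. We show that the $p$-adic $L$-function is then non-zero for a suitable test vector. Consequently, for all but finitely many $b$, the central value vanishes for only boundedly many $a$ in the interpolation range. The full statement is Theorem \ref{main}.

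\subsubsection*{Sets of positive density}
We first continue $\cl L_p$ to a product of two irreducible components of eigencurves. By a theorem of Liu, Truong, Xiao and Zhao \cite{LTXZ}, each component contains a positive proportion of the newforms of large weight in a congruence class. We do not know which newforms these are, and they satisfy no known trace formula. So we prove a non-vanishing theorem for \emph{arbitrary} sets of positive density (Theorem \ref{dense}). This result involves no prime $p$ and no residual hypothesis.

Its proof pairs the reproducing kernels of the two sets over the square of the modular curve. The neighbourhoods of finitely many Hecke correspondences contribute a positive amount. Averaging the test vector at the second real place makes the rest of the Hilbert kernel small in $L^2$. Translating at the first real place, and applying Ratner's theorem, shows that this small remainder cannot concentrate where the elliptic kernel lives.

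\subsubsection*{Remark}
Ratner's theorem was first applied to the non-vanishing of $p$-adic $L$-functions by Vatsal \cite{Va}, in the anticyclotomic setting; see also \cite{CV}. Our use of it is closer to that of Nelson and Venkatesh \cite{NV}, who average Gan--Gross--Prasad periods of one fixed form over a complete family. For averages of triple product values over complete families, see \cite{FW}. Our argument does not apply to ordinary families, since these contain only boundedly many forms of each weight.

\section{General conventions}

Let $\sigma_1,\sigma_2$ be the real places of $F$. Put $G=\operatorname{Res}_{F/\Q}\PGL_2$ and $H=\PGL_{2,\Q}\subset G$, and write $G_f,H_f$ for their finite adelic points. Let $G_1=\PGL_2(\R)^+$ at $\sigma_1$ and $G_2=\PGL_2(\R)$ at $\sigma_2$. For $g\in H(\R)^+$ we write $g_i$ for its component in $G_i$, and for $u\in G_2^+$ we write $|u|$ for its distance from $1$. Let $\omega_R$ be the bi-$\SO(2)$-invariant probability measure on the sphere of radius $R$ in $\PGL_2(\R)^+$.

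The adelic quotients $[G]$ and $[H]$ carry their invariant probability measures. The group $G_f\times G_2$ acts freely on $[G]$, since an element of $G(\Q)$ is determined by its $\sigma_1$-component. The height $\hgt$ is $y_1y_2$ on a Siegel set of $[G]$, and $y$ on a Siegel set of $[H]$. In both cases $\{\hgt>T\}$ has volume $O(1/T)$.

Fix an even $k_2\geqslant2$. Throughout, $\Pi$ is a cuspidal representation of $G$ of weight $(k,k_2)$, and $\Sigma$ is one of $H$ of weight $\ell$; we call $k$ the weight of $\Pi$. Both are tempered, by Deligne and Blasius \cite{Bl}. A vector of $\Pi$, resp.\ $\Sigma$, is \emph{minimal} if it has weight $(k,-k_2)$ under $\SO(2)^2$, resp.\ weight $\ell$ under $\SO(2)$. The pair is \emph{dominant} if $t=(k-k_2-\ell)/2\geqslant0$. In this case, for minimal vectors $\varphi$ and $f$, we put
\[ P(\varphi,f)=\int_{[H]}\varphi\cdot\overline{\mathsf R^tf}, \]
where $\mathsf R$ is the raising operator. By Ichino's formula \cite{Ic}, $P\ne0$ implies $L(\Pi\times\Sigma,\frac12)\ne0$. Here $L(\Pi\times\Sigma,s)$ is the $L$-function of $\operatorname{As}(\Pi)\otimes\Sigma$.

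The pair is \emph{locally distinguished} if $\Pi_v\otimes\Sigma_v$ has a non-zero $H(\Q_v)$-invariant functional for every finite $v$. By \cite{Pr,Ga} this means that $\varepsilon(\Pi_v\times\Sigma_v,\frac12)=\eta_{F,v}(-1)$ for all such $v$, where $\eta_F$ is the quadratic character of $F$. This is the root number condition of \cite{KL}.

\begin{lemma}\label{translate}
If the pair is not dominant, or if $P(\varphi,f)=0$, then $\int_{[H]}\varphi(yg_1u)\overline{f(yg)}\,dy=0$ for all $g\in H(\R)^+$ and $u\in G_2^+$.
\end{lemma}
\begin{proof}
Substituting $yg^{-1}$ for $y$, we may take $g=1$. Expand $u\varphi$ in the vectors $\mathsf L_2^j\varphi$, where $\mathsf L_i$ is the lowering operator at $\sigma_i$. Only $j=t$ has the right weight to contribute. As $\mathsf L_1\varphi=0$, we have $\mathsf L_2^t\varphi=(\mathsf L_1+\mathsf L_2)^t\varphi$. Integration by parts now gives a multiple of $P(\varphi,f)$.
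\end{proof}

\section{Hecke traces of dense sets}\label{S3}

\subsection{Setup: dense sets and levels}

\begin{defn}
A set $\cl A$ of representations $\Pi$ is \emph{dense} if their conductors are bounded, and the subset $\cl A_k$ of weight $k$ has $\gg k$ elements for all large $k$ in some arithmetic progression. A dense set $\cl B$ of representations $\Sigma$ is defined in the same way.
\end{defn}

Until the end of \S\ref{S5} we fix dense sets $\cl A,\cl B$ such that every pair in $\cl A\times\cl B$ is locally distinguished. We discard the weights outside the two progressions. We also discard the dihedral members of $\cl A$, of which there are $O(1)$ in each weight. Let $S$ be a non-empty finite set of primes containing those where $F$, or a member of $\cl A$ or $\cl B$, is ramified.

Let $K=\prod K_v\subset G_f$ be neat and equal to $G(\Z_v)$ outside $S$, and put $K_H=K\cap H_f$. Both are given volume $1$. For tempered representations $\pi$ of $G(\Q_v)$ and $\sigma$ of $H(\Q_v)$, put
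\[ I_v(\pi,\sigma)=\int_{H(\Q_v)}\tr\big(e_{K_v}\pi(h)\big)\,\overline{\tr\big(e_{K_{H,v}}\sigma(h)\big)}\,dh, \]
where $e$ denotes the projector onto invariants. This converges absolutely and is continuous in $(\pi,\sigma)$. It is a sum of non-negative integrals of matrix coefficients, and for a distinguished pair it is positive once $K_v$ is small \cite[Theorems 6.2.1 and 6.4.1]{SV}.

Tempered pairs of bounded conductor form finitely many compact connected families, and the $\varepsilon$-factor is constant on each. By compactness we can therefore fix $K$ so that, for $v\in S$, the function $I_v$ has a positive lower bound on $\cl A\times\cl B$. For $v\notin S$, it is positive on all unramified tempered pairs, being a ratio of local $L$-factors \cite[\S2]{Ic}.

Implied constants may depend on $F$, $k_2$, $\cl A$, $\cl B$ and $K$; any other dependence is shown. For $h\in G_f$ put
\[ r(h)=\vol(KhK\cap H_f)/\vol(KhK). \]
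An element $\operatorname{diag}(v^m,1)$ has degree $\asymp v^m$ for $H$ and $\asymp v^{2m}$ for $G$. So the Cartan decomposition shows that $r$ is bounded and tends to $0$ at infinity. Thus $r_\Omega=\sup_{h\notin\Omega}r(h)$ tends to $0$ as $\Omega$ increases through compact bi-$K$-invariant subsets of $G_f$.

\subsection{Positivity}
Define functions on $G_f$ and $H_f$ by
\[ A_k(h)=\frac1k\sum_{\Pi\in\cl A_k}\tr\big(e_K\Pi_f(h)\big),\qquad
B_\ell(h)=\frac1\ell\sum_{\Sigma\in\cl B_\ell}\tr\big(e_{K_H}\Sigma_f(h)\big). \]

\begin{prop}\label{positive}
There is $\eta>0$ such that, for each sufficiently large $\Omega$, we have $\operatorname{Re}\int_{\Omega\cap H_f}A_k\overline{B_\ell}\geqslant\eta$ for all large $k$ and $\ell$ in the two progressions.
\end{prop}
\begin{proof}
If $\cl A_k$ is replaced by the set of all representations of weight $k$, then $A_k$ converges pointwise to $c\cdot1_K$ for some $c>0$. This follows from the trace formula for the definite quaternion algebra over $F$ of discriminant $1$, in which all terms but the identity are bounded in $k$. The Eichler--Selberg formula gives the same for $H$.

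Let $(A,B)$ be a pointwise limit of pairs $(A_k,B_\ell)$ with $k,\ell\to\infty$. Both $A$ and $c1_K-A$ are positive definite. Hence convolution by $A$ has norm at most $c$ on $L^2(G_f)$, and $\|A\|_2\leqslant c$. Similarly $\|B\|_2\ll1$. It follows that
\[ \int_{H_f\smallsetminus\Omega}|AB|\ll r_\Omega^{1/2}. \]
So $Q(A,B)=\int_{H_f}A\overline B$ is continuous on the compact set of limit pairs, and it suffices to prove $Q(A,B)>0$.

Passing to a subsequence, the normalised counting measures of $\cl A_k$ and $\cl B_\ell$ converge to non-zero measures $m,m'$ on the products of the local tempered duals. By the first paragraph, their projections away from $S$ are $\rho\Pl$ and $\rho'\Pl'$. Here $\Pl,\Pl'$ are the products of the spherical Plancherel measures, and $\rho,\rho'\geqslant0$ are bounded. For a finite set $T\supset S$ we have, uniformly in $T$,
\[ \int_{H(\Q_T)}A\overline B=\iint\prod_{v\in T}I_v\,dm\,dm'\gg\iint\prod_{v\in T\smallsetminus S}I_v\,dm\,dm'. \]
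For $v\notin S$, Plancherel inversion shows that $\nu_v=I_v\cdot(\Pl_v\otimes\Pl'_v)$ is a probability measure with marginals $\Pl_v$ and $\Pl_v'$. Put $\nu=\bigotimes\nu_v$. Letting $T$ grow, martingale convergence gives $Q(A,B)\gg\int(\rho\otimes\rho')\,d\nu$.

For large $T$ there is a set $J$ of positive measure in the coordinates $T\smallsetminus S$, above which $\rho>0$ with conditional probability greater than $\frac12$. There is a similar set $J'$ for $\rho'$. The remaining factors of $\nu$ have the correct marginals, so above each point of $J\times J'$ we have $\rho\otimes\rho'>0$ with positive probability. Finally $\nu(J\times J')>0$, because each $I_v$ is positive.
\end{proof}

\section{A consequence of Ratner's theorem}

Put $X=[G]/K$ and $Y=[H]/K_H$. Define subsets of $X^2$ and $Y^2$ by
\[ \cl G=\{(x,xhu):h\in G_f,\ u\in G_2\},\qquad \cl G_H=\{(y,yh):h\in H_f\}. \]
By freeness, a point of $\cl G$ determines $u$ and the double coset $KhK$. Let $Z(h,\epsilon)\subset\cl G$ be the part with double coset $KhK$ and $|u|\leqslant\epsilon$.

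\subsection{Limits of translated measures}

\begin{lemma}\label{ratner}
Let $\mu$ be a finite measure on $X^2$, and average it against $\omega_R$ under the diagonal action of $G_1$. As $R\to\infty$ these averages converge to a measure $\bar\mu$, and
\[ \bar\mu\ll\mu(X^2\smallsetminus\cl G)\,dx\,dy+\sum_{h\in K\backslash G_f/K}\bar\mu_h. \]
Here $\ll$ is an inequality up to a constant, and $\bar\mu_h$ is the image of $dx\otimes\mu_h$ under $(x,u)\mapsto(x,xhu)$, for a measure $\mu_h$ on $G_2$ with $\mu_h(|u|\leqslant\epsilon)=\mu(Z(h,\epsilon))$.

Similarly, the averages of a finite measure on $Y^2$ converge to the sum of an absolutely continuous measure and a measure carried by $\cl G_H$.
\end{lemma}
\begin{proof}
By Ratner \cite{Ra}, the closure of the $G_1$-orbit of a point $(x,y)$ is homogeneous of finite volume. By Shah \cite[Corollary 1.2]{Sh2}, the expanding spheres in the orbit equidistribute in this closure. The closure comes from a connected $\Q$-subgroup $L\subset G\times G$ \cite[Proposition 3.2]{Sh1}.

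Since $G$ is $\Q$-simple and adjoint, $L$ surjects onto both factors, and is either $G\times G$ or the graph of an automorphism. Such an automorphism preserves the $\sigma_1$-factor, so it is conjugation by an element of $G(\Q)$. This means that $(x,y)\in\cl G$.

So for a point outside $\cl G$ the closure is a connected component of $X^2$. For the point $(x,xhu)$ it consists of the points $(x',x'hu)$, with $x'$ in a connected component of $[G]/(K\cap hKh^{-1})$. The number of these components is bounded independently of $h$, since $\det(K\cap hKh^{-1})$ contains the units outside $S$. Now integrate over $\mu$. The argument for $Y^2$ is the same.
\end{proof}

\subsection{Restriction to the modular curve}

\begin{prop}\label{decouple}
Let $\Lambda_n$ be functions on $X^2$ which are smooth along $G_2\times G_2$. Suppose that, for each invariant differential operator $\cl D$ on $G_2\times G_2$, the measures $|\cl D\Lambda_n|^2dx\,dy$ converge vaguely to a finite measure. Let $\mu$ be the limit for $\cl D=1$, and put
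\[ \Theta=\mu(X^2\smallsetminus\cl G)+\limsup_{\epsilon\to0}\ \epsilon^{-3}\sum_{h\in K\backslash G_f/K}r(h)\,\mu(Z(h,\epsilon)). \]
Let $\Lambda'_n\in L^2(Y^2)$ have norm $O(1)$. Then, along a subsequence, we have for every compact $W\subset Y^2$
\[ \liminf_{R\to\infty}\limsup_{n\to\infty}\int\!\!\int_W\big|\Lambda_n(xg_1,yg_1)\Lambda_n'(xg,yg)\big|\,dx\,dy\,d\omega_R(g)\ll\Theta^{1/2}, \]
with a constant independent of $W$.
\end{prop}
\begin{proof}
Average the measures $|\Lambda_n(xg_1,yg_1)|^2dx\,dy$ and $|\Lambda'_n(xg,yg)|^2dx\,dy$ on $Y^2$ against $\omega_R$. Let $\alpha$ and $\beta$ be vague limits of these averages, as $n\to\infty$ and then $R\to\infty$ along subsequences. The required local bound for the first family is given by \eqref{sob} below.

For each $x\in Y$ there are only countably many $y\in Y$ with $(x,y)\in\cl G$. So by Lemma \ref{ratner}, $\beta$ is carried by
\[ E=\cl G_H\cup\{(x,y)\in Y^2:(x,y)\notin\cl G\}. \]
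Approximate $1_E$ in $L^1_{\rm loc}(\alpha+\beta)$ by a continuous function $0\leqslant\psi\leqslant1$. Apply Cauchy--Schwarz separately with the weights $\psi$ and $1-\psi$. This bounds the left side of the proposition by $(\alpha(E)\beta(Y^2))^{1/2}$. It remains to prove $\alpha(E)\ll\Theta$.

Let $j_\epsilon\ll\epsilon^{-3}$ be a continuous probability density on $\{|u|\leqslant\epsilon\}$. For a smooth function $\phi$ on $G_2^2$, Sobolev's inequality gives
\begin{equation}\label{sob}
|\phi(1,1)|^2\leqslant2\iint|\phi(u,u')|^2j_\epsilon(u)j_\epsilon(u')+O(\epsilon^2)\sum_{\cl D}\iint_{|u|,|u'|\leqslant1}|\cl D\phi|^2,
\end{equation}
for a fixed finite set of operators $\cl D$. Take $\phi(u,u')=\Lambda_n(xug_1,yu'g_1)$. The map $Y\times G_2\to X$, $(y,u)\mapsto yu$, is a local diffeomorphism which preserves measure up to a constant. So in the limit $\alpha\leqslant2\alpha_\epsilon+\alpha'_\epsilon$, where $\alpha'_\epsilon$ has mass tending to $0$ with $\epsilon$ on each compact set. The measure $\alpha_\epsilon$ is obtained by pulling $\bar\mu$ back to $(Y\times G_2)^2$, multiplying by $j_\epsilon\otimes j_\epsilon$, and projecting to $Y^2$.

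The first term in Lemma \ref{ratner} contributes $O(\mu(X^2\smallsetminus\cl G))$ to $\alpha_\epsilon(E)$. Since $\cl G$ is stable under $G_2^2$, the other terms contribute only at points $(x,xh')$ with $h'\in H_f$. The corresponding points of $X^2$ are $(x',x'h'u^{-1}u')$ with $x'=xu$.

For a given double coset $K_Hh'K_H$, these $x'$ fill an $\epsilon$-tube in $[G]/(K\cap h'Kh'^{-1})$. Its volume, counted with multiplicity, is $\asymp\epsilon^3\vol(K_Hh'K_H)/\vol(Kh'K)$. Summing over $h'\in KhK$, we find that $\bar\mu_h$ contributes
\[ \ll\epsilon^{-6}\cdot\epsilon^3r(h)\cdot\mu_h(|u|\leqslant2\epsilon). \]
Sum over $h$ and let $\epsilon\to0$.
\end{proof}

\section{Periods over dense sets}\label{S5}

\begin{theorem}\label{dense}
Let $\cl A,\cl B$ be dense sets such that every pair in $\cl A\times\cl B$ is locally distinguished. Then there is a dominant pair $(\Pi,\Sigma)\in\cl A\times\cl B$, with minimal vectors $\varphi,f$ spherical outside $S$, such that $P(\varphi,f)\ne0$. In particular $L(\Pi\times\Sigma,\frac12)\ne0$.
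\end{theorem}

For the rest of this section we suppose that all these periods vanish.

\subsection{The kernels}
Let $N$ be large. Let $\varphi_i$ run over orthonormal bases of the $K$-fixed minimal vectors of the $\Pi\in\cl A$ with $N\leqslant k\leqslant2N$. Define $f_j$ in the same way from $\cl B$. There are $O(N^2)$ of each. For a parameter $s>0$, with $\omega_s$ viewed on $G_2$, put
\[ \cl K_0(x,y)=\frac1N\sum_i\overline{\varphi_i(x)}\varphi_i(y),\qquad \cl K(x,y)=\int\cl K_0(xu,yu)\,d\omega_s(u), \]
and put $\cl K'(x,y)=N^{-1}\sum_j\overline{f_j(x)}f_j(y)$. Lemma \ref{translate} gives
\begin{equation}\label{zero}
\int_{[H]}\cl K(xg_1,yg_1)\overline{\cl K'(xg,yg)}\,dy=0\qquad(x\in[H],\ g\in H(\R)^+).
\end{equation}

All the $\varphi_i$ have the same component $v$ at $\sigma_2$. So $\cl K'$, and each $G_2\times G_2$-derivative of $\cl K$, is bounded in $L^2$ as $N\to\infty$. There is a quantity $\epsilon_s$, tending to $0$ as $s\to\infty$, with the following two properties.
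\begin{itemize}
\item We have $\|\cl K\|_2\ll\epsilon_s$. Indeed $\|\cl K\|_2^2\ll\iint|\langle uv,u'v\rangle|^2d\omega_s(u)\,d\omega_s(u')$, and matrix coefficients decay.
\item The operator $\omega_s$ has norm at most $\epsilon_s$ on the orthogonal complement of the characters in $L^2([G])$. This follows from the bound towards the Ramanujan conjecture at $\sigma_2$ in \cite{GJ}.
\end{itemize}

Write $z\in H(\R)^+$ in polar form $z=r_\theta\exp\zeta$, with $r_\theta$ a rotation and $\zeta$ symmetric with eigenvalues $\pm|\zeta|$. The lowest weight vector of weight $k$ has matrix coefficient $c_k(z)=e^{ik\theta}(\cosh|\zeta|)^{-k}$. Put $B(\delta)=\{|\theta|\leqslant\delta,\ |\zeta|\leqslant\delta\}$.

\begin{lemma}\label{diag}
The functions $D=N^{-2}\sum|\varphi_i|^2$ and $D'=N^{-2}\sum|f_j|^2$ are $\ll1+\hgt/N$. They are $\ll\hgt^{-10}$ when $\hgt\geqslant N^3$, resp.\ $\hgt\geqslant N^{3/2}$.
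\end{lemma}
\begin{proof}
Let $V=K\times V_1\times V_2$. Here $V_1=\{|\theta|\leqslant c/N,\ |\zeta|\leqslant c/\sqrt N\}$ with $c$ small, and $V_2\subset G_2$ is a small ball invariant under conjugation by $\SO(2)$. Each $\varphi_i$ is an eigenvector of $1_V$, with eigenvalue $\gg\vol V\asymp N^{-2}$. Bessel's inequality for $y\mapsto\sum_\gamma1_V(x^{-1}\gamma y)$ therefore gives
\[ D(x)\ll\#\{\gamma\in G(\Q):x^{-1}\gamma x\in VV^{-1}\}. \]
For such a $\gamma$, or a product of two of them, $\tr^2/\det-4$ is an integer of $F$ which is small at both places. So it is zero, and these $\gamma$ lie in a single unipotent subgroup.

The logarithm of an element of $V_1V_1^{-1}$ has rotation component $O(1/N)$. If the logarithm is nilpotent, its norm is then $O(1/N)$. So we are counting, in a box of area $O(1/N)$, points of a lattice in $\R^2$ whose non-zero points satisfy $|n_1n_2|\gg1/\hgt(x)$. There are $O(1+\hgt(x)/N)$ of these. The same proof applies to $D'$.

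For the last assertion, integrate by parts $j$ times in the Fourier expansion of the cusp form $\varphi_i$. Each derivative costs $O(N)$, so $|\varphi_i|\ll_j(N\hgt)^{O(1)}(N/\hgt^{1/2})^j$. For $f_j$ the last factor is replaced by a power of $N/\hgt$.
\end{proof}

\subsection{Behaviour near Hecke correspondences}
Let $\delta=\delta_N\to0$, and let $E\subset G_f$ be compact and bi-$K$-invariant. For $x\in[G]$, define $\Psi_0(x)$ and $\Psi(x)$ in $L^2(E\times B(\delta))$ to be the functions $(h,z)\mapsto\cl K_0(x,xhz_1)$ and $(h,z)\mapsto\cl K(x,xhz_1)$. Thus $\Psi=\omega_s\Psi_0$. For $x\in[H]$ define $\Psi'(x)$ on $(E\cap H_f)\times B(\delta)$ in the same way from $\cl K'$. The means of $\Psi_0$ and $\Psi'$ are
\[ \Phi(h,z)=\frac1N\sum_{N\leqslant k\leqslant2N}kA_k(h)c_k(z),\qquad
\Phi'(h,z)=\frac1N\sum_{N\leqslant\ell\leqslant2N}\ell B_\ell(h)c_\ell(z). \]

\begin{lemma}\label{near}
Let $C'$ be a compact set. The following hold for $N$ large.
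\begin{enumerate}
\item We have $\|\Psi_0(x)\|\ll1$ for $x\in C'$, with a constant independent of $E$ and $C'$. The same holds for $\Psi'$, and with $\cl K_0$ replaced by a fixed $G_2\times G_2$-derivative.
\item We have $\int_{\hgt>T}\|\Psi_0\|\ll_ET^{-1/2}+o(1)$, and likewise for $\Psi'$. Hence $\|\Phi\|\ll1$.
\item We have $\int_{C'}\|\Psi(x)-\Phi\|^2dx\ll\epsilon_s^2+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n(x)$ be the maximal multiplicity of the map $(h,z,u)\mapsto xhz_1u$ on $E\times B(\delta)\times\{|u|\leqslant1\}$. Sobolev's inequality in $u$, and orthogonality, give
\[ \|\Psi_0(x)\|^2\ll n(x)\sum_{\cl D}\int_{[G]}|\cl D_y\cl K_0(x,y)|^2dy\ll n(x)D(x). \]
Since $G_f\times G_2$ acts freely and $\delta\to0$, we have $n(x)=1$ on $C'$ for large $N$. In general $n(x)\ll_E\hgt(x)$. Now (1) and (2) follow from Lemma \ref{diag}; the $o(1)$ term is $O_E(N^{-1/2}\log N)$. The other cases of (1) and (2) are identical.

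The function $\Psi_0$ is invariant under an open subgroup of $G_f$ depending only on $E$, so only finitely many characters of $[G]$ are relevant to it. It is orthogonal to the non-trivial ones, as no $\Pi\in\cl A$ is dihedral. By (2), the projection of $\Psi_0\cdot1_{\hgt\leqslant T}$ to the characters is therefore $\Phi+O_E(T^{-1/2})+o(1)$. For large $T$ we have $\Psi=\omega_s(\Psi_0\cdot1_{\hgt\leqslant T})$ on $C'$. Apply the bound for $\omega_s$ together with (1), and let $T\to\infty$.
\end{proof}

\subsection{The main term}
Fix a large $s$, a large $\Omega$, and a large compact $K_H$-stable set $C\subset[H]$.

We now choose $\delta_N$. For $C'$ and $E$ in exhausting sequences, consider the measures
\begin{equation}\label{atom}
\Big(\int_{C'}\int_E\int_{|u|\leqslant1}\big(|\cl K(x,xhz_1u)|^2+|\Phi(h,z)|^2\big)\,du\,dh\,dx\Big)\,dz.
\end{equation}
They are locally bounded, by the $L^2$ bound for $\cl K$ and Schur orthogonality for the $c_k$. Pass to a subsequence on which they all converge. Let $\delta_N\geqslant N^{-1/2}$ tend to $0$ so slowly that, in each case, the mass of $B(\delta_N^2)$ tends to the mass of the limit measure at $z=1$.

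Put $\chi_0(\theta)=\max(0,1-|\theta|)$ and $\chi(z)=\chi_0(\theta/\delta)1_{|\zeta|\leqslant\delta}$. Let $\xi$ be a smooth function on $G_2$ of small support, equal to $1$ near the identity. Define
\[ M(x,y)=\sum_{\gamma\in G(\Q)}m(x^{-1}\gamma y),\qquad m(hz_1u)=1_\Omega(h)\,\chi(z)\,\Phi(h,z)\,\xi(u). \]

\begin{lemma}\label{mainterm}
There is $\eta'>0$, independent of $s$, $\Omega$ and $C$, with the following property. If the support of $\xi$ is small enough in terms of $\Omega$ and $C$, then for $g$ in any given compact set and $N$ large,
\[ \operatorname{Re}\int_C\int_{[H]}M(xg_1,yg_1)\overline{\cl K'(xg,yg)}\,dy\,dx\geqslant\eta'-O\big(\vol([H]\smallsetminus C)\big). \]
\end{lemma}
\begin{proof}
Suppose that $\gamma$ contributes, so that $w=x^{-1}\gamma y$ lies in $\Omega\times gB(\delta)g^{-1}\times\operatorname{supp}\xi$. Write a bar for the involution of $F/\Q$. Then $\gamma\bar\gamma^{-1}=xw\bar w^{-1}x^{-1}$ is bounded at the finite places and close to $1$ at infinity. So it equals $1$, and $\gamma\in H(\Q)$. Up to a positive constant, the inner integral is therefore $\langle\chi\Phi,\Psi'(xg)\rangle$, taken over $(\Omega\cap H_f)\times B(\delta)$.

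By Lemma \ref{near}(1) and (2), replacing $C$ by $[H]$ changes the outer integral by $O(\vol([H]\smallsetminus C))+o(1)$. The integral then becomes
\[ \langle\chi\Phi,\Phi'\rangle=\frac1{N^2}\sum_{k,\ell}k\ell\cdot\delta\,\widehat{\chi_0}\big(\delta(k-\ell)\big)\int_{|\zeta|\leqslant\delta}(\cosh|\zeta|)^{-k-\ell}\cdot\int_{\Omega\cap H_f}A_k\overline{B_\ell}. \]
The integral over $\zeta$ is $\asymp1/N$, and the last integral has real part at least $\eta$ by Proposition \ref{positive}. The Fej\'er weights $\delta\widehat{\chi_0}(\delta(k-\ell))$ are non-negative, and their sum over the two progressions is $\gg N$. So the real part of the total is $\gg\eta$.
\end{proof}

\subsection{The remainder}

\begin{proof}[Proof of Theorem \ref{dense}]
We apply Proposition \ref{decouple} to $\Lambda=\cl K-M$ and $\Lambda'=\cl K'$, along a subsequence. For $x$ in a compact set and $N$ large we have $\int|M(x,y)|^2dy\ll\|\Phi\|^2\ll1$, and similarly for each derivative. So the limit measures are finite. The limit of $|M|^2$ is carried by $\cl G$, whence $\mu(X^2\smallsetminus\cl G)\ll\epsilon_s^2$.

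Next we bound the mass of $Z(h,\epsilon)$ for small $\epsilon$. By the choice made after \eqref{atom}, only $z\in B(\delta_N^2)$ contributes, and there $\chi=1+o(1)$. By Lemma \ref{near}(1) for derivatives, replacing $u$ by $1$ changes $\cl K(x,xhz_1u)$ by $O_s(\epsilon)$ in $L^2(E\times B(\delta))$, uniformly in $E$. Hence
\[ \epsilon^{-3}\sum_{KhK\subset E}\mu(Z(h,\epsilon))\ll\sup_{C'}\limsup_N\int_{C'}\|\Psi(x)-1_\Omega\Phi\|^2dx+O_s(\epsilon^2). \]
By Lemma \ref{near}, the first term is $O(\epsilon_s^2)$ for $E=\Omega$, and $O(1)$ for every $E$. Therefore $\Theta\ll\epsilon_s^2+r_\Omega$.

It remains to treat the region $x\in C$, $\hgt(y)>T$ of $[H]^2$. For large $T$, the function $M(xg_1,yg_1)$ vanishes there once $N$ is large. Sobolev's inequality in the first variable, and Lemma \ref{diag}, give
\[ \int_C|\cl K(xg_1,yg_1)|^2dx\ll_{C,s}\int D(yg_1u)\,d\omega_s(u)\ll1+O_{g,s}\big(\hgt(y)^2/N\big). \]
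Also $\int|\cl K'(xg,yg)|^2dx=D'(yg)$. By Cauchy--Schwarz in $x$, and Lemma \ref{diag} for $D'$, this region contributes $O_{C,s}(1/T)+O_{C,s,g}(N^{-1/4})$.

Now integrate \eqref{zero} over $x\in C$, average against $\omega_R$, and write $\cl K=M+\Lambda$. Let $N\to\infty$ and then $R\to\infty$. Lemma \ref{mainterm} and Proposition \ref{decouple} give
\[ \eta'\ll\epsilon_s+r_\Omega^{1/2}+\vol([H]\smallsetminus C)+O_{C,s}(1/T). \]
This is false if we take first $s$, $\Omega$ and $C$, and then $T$, large enough.
\end{proof}

\section{Continuation along the eigencurves}

\subsection{Setup: families and higher Coleman theory}
Let $p=\pp_1\pp_2$ be odd and split. Fix $\overline\Q_p\simeq\C$ so that $\sigma_i$ corresponds to $\pp_i$. Let $\cl W$ be the identity component of weight space, with universal character $\kappa$.

Let $\uP$ and $\uS$ be families over small affinoid discs $\cl U,\cl U'\subset\cl W$ around $0$, as in \cite[\S8.1]{KL}, with trivial central characters. They have weights $(k_1+2\kappa,k_2)$ and $\ell_0+2\kappa'$, and constant slopes less than $k_1-1$ and $\ell_0-1$. They pass through stabilisations of cuspidal representations $\Pi[0]$ and $\Sigma[0]$ which are unramified at $p$. For $\gamma\in G_f$ trivial at $p$, let $\cl L_p(\uP\times\uS;\gamma)$ be the function of \cite[\S8]{KL} formed with the $\gamma$-translate of the Hilbert new vector.

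Choose $S\not\ni p$ containing the ramified primes. All tame levels $K$ below are maximal outside $S$, and we take invariants under the centre. We use the following results of \cite{KL}. They hold over any affinoid of $\cl W$, on a sufficiently small neighbourhood of the $\pp_1$-multiplicative locus. Put $k=k_1+2\kappa$.
\begin{enumerate}
\item[(a)] There is a filtered sheaf $\cl N$ of nearly overconvergent forms of weight $(k,2-k_2)$, with overconvergent subsheaf $\operatorname{Fil}_0$. The operator $U=U_{\pp_1}$ is compact on their cohomology complexes. The slope $\leqslant h$ part for $\cl N$ agrees with that for $\operatorname{Fil}_n$ when $n\geqslant2h$ (\S4.3).
\item[(b)] After inverting $\prod_{0\leqslant i<n}(k-2-i)$, there is a retraction $e^\dagger:H^1(\operatorname{Fil}_n)\to H^1(\operatorname{Fil}_0)$ with kernel the image of $\nabla_1$ (\S4.4).
\item[(c)] The slope $\leqslant h$ complex for $\operatorname{Fil}_0$ is perfect. In an integer weight $k>h+1$ it specialises to the classical one (\S4.5).
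\item[(d)] There is a pushforward $\iota_*$ from nearly overconvergent elliptic forms of weight $k-k_2$ to $H^1(\cl N)$ (\S5).
\item[(e)] Let $(\Pi,\Sigma)$ be a dominant pair of small slope, unramified at $p$, and let $f^{[p]}$ be the $p$-depletion of $f\in\Sigma$. Pairing $\iota_*\nabla^tf^{[p]}$ with the stabilised dual classes of $\Pi$ gives the periods $\overline{P(\varphi,f)}$ of vectors spherical at $p$, multiplied by a non-zero period and by an Euler factor (\S8.2).
\end{enumerate}
The Euler factor in (e) is the inverse of a tempered local $L$-factor at $\frac12$, so it is non-zero. The computation is local at $p$, and applies to arbitrary vectors away from $p$.

\subsection{The components}
The slope decompositions of $H^1(\operatorname{Fil}_0)$ glue to a coherent sheaf $\cl M_K$ on $\cl W\times\mathbb G_m$, as in \cite[\S6.1]{BP}. It has an action of $U$ and of the Hecke operators outside $Sp$. The definite quaternion algebra over $F$ of discriminant $1$ gives another such sheaf, with $k_2$ fixed \cite{Bu}.

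Form the eigenvariety of the direct sum of these two sheaves. Let $\cl C$ be the normalisation of its irreducible component containing $\uP$. This component is contained in the supports of both sheaves, since both contain the classical points of $\uP$, by Jacquet--Langlands. It does not change when $K$ shrinks. Let $\cl C'$ be the normalised component of the cuspidal Coleman--Mazur eigencurve containing $\uS$. After extending scalars, $\cl C\times\cl C'$ is smooth and connected.

Call a point of $\cl C$ or $\cl C'$ \emph{good} if its weight is a sufficiently large integer, and its slope is at most a quarter of its weight. A good point is classical and cuspidal. It is unramified at $p$, because a Steinberg point of weight $k$ has slope $(k-2)/2$. We write $\Pi_x$ and $\Sigma_y$ for the representations at good points $x$ and $y$.

Let $\cl V_K$ be the torsion-free quotient of the pullback of $\cl M_K$ to $\cl C$. Let $\cl V'_K$ be the sheaf on $\cl C'$ of families of overconvergent cusp forms of tame level $K_H$ with the tautological Hecke eigenvalues. Both are vector bundles.

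\begin{lemma}\label{fibres}
At good points, the fibres of $\cl V_K$ and $\cl V'_K$ are the full classical eigenspaces $\Pi_{x,f}^K$ and $\Sigma_{y,f}^{K_H}$. The good points giving any one representation contribute a bounded amount to the degree of $\cl C$, resp.\ $\cl C'$, over $\cl W$.
\end{lemma}
\begin{proof}
The classical $H^0$ and $H^2$ vanish in weight $(k,2-k_2)$ for $k>2$. So by (c), $\cl M_K$ is flat over $\cl W$ near $x$, and its formation commutes with specialisation. The two roots of the Hecke polynomial at $\pp_1$ have different slopes. So the generalised eigenspace of $x$ is $\Pi_{x,f}^K$, and its dimension bounds the local degree.

In the limit over $K$, the fibre of $\cl V_K$ is a non-zero quotient of the irreducible representation $\bigotimes_{v\in S}\Pi_{x,v}$. So it is the whole representation, and we may take $K$-invariants. For $\cl V'_K$ the argument is the same, with ``subrepresentation'' in place of ``quotient''. Indeed, the eigenvectors form a saturated subsheaf, so its fibre injects into the eigenspace.
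\end{proof}

\begin{lemma}\label{signs}
If $(\Pi[0],\Sigma[0])$ is locally distinguished, so is $(\Pi_x,\Sigma_y)$ for all good $x,y$.
\end{lemma}
\begin{proof}
The connected curve $\cl C$ carries a two-dimensional Galois pseudocharacter. So at a place $\mathfrak q\nmid p$ the semisimplified restriction to inertia is constant. If it is of supercuspidal type, the determinant leaves only finitely many local parameters, and the parameter is constant.

If one classical point is special at $\mathfrak q$, the generic monodromy is non-zero. The Frobenius eigenvalues then have ratio $\operatorname{Nm}\mathfrak q$ everywhere. By temperedness all classical points are special, with the same quadratic twist. In the remaining case all classical points are principal series of one inertial type.

The same holds for $\cl C'$. So the local components stay in a single connected family of tempered pairs, on which the $\varepsilon$-factor is constant. At $p$ all the pairs are unramified.
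\end{proof}

\subsection{The pushforward in all weights}
The powers of $\nabla$ used in \cite{KL} are those of \cite{AI}, which exist only over small regions of weight space. We remove this restriction using \cite{GPR}, as suggested in \cite[Remark 6.4]{KL}.

Let $\mathcal N^\dagger$ be the space of functions on neighbourhoods of the closure of the Igusa tower in the de Rham torsor of the modular curve. By \cite[Theorem A]{GPR}, locally analytic functions on $\Z_p$ act on $\mathcal N^\dagger$, with the identity acting as $\nabla$ and $1_{\Z_p^\times}$ as $p$-depletion. This defines $\nabla^\tau f^{[p]}$ for any affinoid family of characters $\tau$ and of overconvergent forms $f$.

\begin{lemma}\label{push}
The slope $\leqslant h$ projection of $\iota_*$ extends to affinoid families of weight $k-k_2$ in $\mathcal N^\dagger$, compatibly with base change and with change of $h$.
\end{lemma}
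\begin{proof}
A section of $\cl N$ is an overconvergent form with values in the analytic functions on a bundle of unit discs, inside the affine line of splittings of the Hodge filtration at $\pp_1$. An element $\phi\in\mathcal N^\dagger$ of the given weight is the same kind of object, but is defined only near the unit root splitting.

Let $\operatorname{Fr}$ be the quotient by the canonical subgroup at $\pp_1$. Up to its normalising scalar, $U$ is $\tr_{\operatorname{Fr}}\circ\check\pi^*$, where $\check\pi^*:\cl N\to\operatorname{Fr}^*\cl N$ comes from the dual isogeny. So for sections of $\iota^*\cl N$ we have, up to the same scalars,
\begin{equation}\label{Um}
U^m\iota_*\phi=\tr_{\operatorname{Fr}^m}\iota_*\big((\check\pi^*)^m\phi\big).
\end{equation}
By \cite[Lemma 3.8]{KL}, $\check\pi^*$ is pullback by an affine map of the discs with linear coefficient $p/\operatorname{Ha}^{p+1}$. It respects the unit root splitting.

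Over the ordinary locus, its $m$-th iterate therefore maps the unit disc to the disc of radius $p^{-m}$ about that splitting. For large $m$ this lies in the domain of $\phi$. By quasi-compactness the same holds over a small strict neighbourhood of the ordinary locus. Thus the right side of \eqref{Um} is defined for $\phi\in\mathcal N^\dagger$ and large $m$, and increasing $m$ by $1$ applies $U$. Project it to slope $\leqslant h$ and apply $U^{-m}$.
\end{proof}

\begin{prop}\label{continue}
Suppose that $\cl L_p(\uP\times\uS;\gamma)=0$ for every $\gamma$. Then for every dominant pair of good points $(x,y)$, the period $P$ vanishes on the minimal vectors of $\Pi_x$ and $\Sigma_y$ which are spherical outside $S$.
\end{prop}
\begin{proof}
Put $\tau=\kappa-\kappa'+(k_1-k_2-\ell_0)/2$. By Lemma \ref{push}, the maps $f\mapsto e^\dagger e^{\leqslant h}\iota_*\nabla^\tau f^{[p]}$ glue to a meromorphic morphism
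\[ \cl L_K:\operatorname{pr}_2^*\cl V'_K\dashrightarrow\operatorname{pr}_1^*\cl V_K \]
on $\cl C\times\cl C'$. At a good $x$ we may take $n=k/2$ in (a) and (b), so there is no pole at $x$. By (e) and Lemma \ref{fibres}, $\cl L_K$ vanishes at a dominant good pair exactly when $P$ vanishes on all its minimal vectors of level $K\times K_H$.

Now take a dominant good pair in $\cl U\times\cl U'$. The hypothesis says that $P(\varphi,f)=0$ when $f$ is the new vector and $\varphi$ is any prime-to-$p$ translate of the new vector. By irreducibility and $H_f$-invariance, $P$ vanishes on all minimal vectors spherical at $p$. Such pairs are Zariski dense in $\cl U\times\cl U'$. So $\cl L_K$ vanishes on an open subset of $\cl C\times\cl C'$, and hence everywhere.
\end{proof}

\section{Non-vanishing of the $p$-adic $L$-function}

\subsection{Density of the components}

\begin{defn}
A family is \emph{thick} if the representations at the good points of its component form a dense set. It is \emph{generic} if its residual representation $\bar\rho$ is absolutely irreducible and, at $\pp_1$ (resp.\ $p$), is reducible with inertial characters $\omega^j$ and $\omega^{i+j+1}$, where $2\leqslant i\leqslant p-5$. Here $\omega$ is the mod $p$ cyclotomic character.
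\end{defn}

For example, the local condition holds for any family congruent to an ordinary form of weight between $4$ and $p-3$.

We need the following result of Liu, Truong, Xiao and Zhao. Let $p\geqslant11$, and take a projective arithmetic module \cite[Definition 8.2]{LTXZ} whose local type is as above. Let $Q$ be an irreducible factor, of positive slopes, of its characteristic series of $U_p$. Then at every weight the slopes of $Q$ are the positive slopes of the ghost series, each repeated a fixed number $m\geqslant1$ of times \cite[Theorems 1.16 and 8.7, and \S9]{LTXZ}. Moreover, in a classical weight $k$ of the relevant congruence class, the first $2k/(p^2-1)+O(1)$ ghost slopes are at most $(k-1)/(p+1)$ \cite[Proposition 4.28]{LTXZ0}. Only $O(1)$ of them are zero.

\begin{prop}\label{thick}
If $p\geqslant11$, a generic family of positive slope is thick.
\end{prop}
\begin{proof}
For $\uS$ the arithmetic module is that of \cite[Example 8.4]{LTXZ}. For $\uP$, take the $\pp_1$-completed homology of the definite quaternion algebra modulo its centre, with coefficients of weight $k_2$ at $\pp_2$, and localise it at $\bar\rho$. This is finite projective over $\cl O[[\PGL_2(\Z_p)]]$, where $\cl O$ is the coefficient ring. Tensor it with $\cl O[[1+p\Z_p]]$, on which $\GL_2(\Q_p)$ acts through the determinant. The result is finite projective over $\cl O[[\GL_2(\Z_p)]]$.

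The local deformation ring acts through the Galois representation over the Hecke algebra, twisted by the universal character. Local--global compatibility at $\pp_1$ \cite{Sk} shows that this action is crystalline on the classical spaces, with the correct Frobenius. It also shows that only Serre weights of the local residual representation occur. So the module is arithmetic.

In either case, the image of the component in $\cl W\times\mathbb G_m$ is cut out by a factor $Q$ as above. So in each large weight $k$ congruent to the initial weight modulo $2(p-1)$, the component has $\gg k$ points of slope at most $k/4$, counted with multiplicity. By Lemma \ref{fibres} they give $\gg k$ distinct representations.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\uP$ and $\uS$ be families as in \S6.1, with $(\Pi[0],\Sigma[0])$ locally distinguished. Suppose that $p\geqslant11$ and that both families are generic and of positive slope. More generally, it suffices that both are thick. Then:
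\begin{enumerate}
\item There is $\gamma$ such that $\cl L_p(\uP\times\uS;\gamma)$ is not identically zero.
\item There is a constant $c$ with the following property. For all but finitely many integers $b\geqslant0$ in $\cl U'$, we have
\[ L(\Pi[a]\times\Sigma[b],\tfrac12)\ne0 \]
for all but at most $c$ of the integers $a\geqslant0$ in $\cl U$ with $k_1+2a\geqslant k_2+\ell_0+2b$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\cl A$ and $\cl B$ consist of the representations at the good points of $\cl C$ and $\cl C'$. They are dense by Proposition \ref{thick}, and all pairs are locally distinguished by Lemma \ref{signs}. Theorem \ref{dense} gives a dominant pair with a non-zero period, on vectors spherical outside $S$. So (1) follows from Proposition \ref{continue}.

For (2), clear the denominator of $\cl L_p(\uP\times\uS;\gamma)$, which depends only on the first variable. Write the result as $\sum_nq_nw^n$, where $w$ identifies $\cl U$ with the unit disc and $q_n\in\cl O(\cl U')$. The $q_n$ have a greatest common divisor, with finitely many zeros. After dividing by it, they generate the unit ideal and still tend to $0$. So $\max_n|q_n(b)|$ is bounded below on $\cl U'$, and is attained only for $n$ in a bounded range.

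By Weierstrass preparation, the number of zeros in $w$ is bounded independently of $b$. Apart from these zeros and finitely many further values of $a$, the period is non-zero by (e). Hence so is the central value.
\end{proof}

\subsubsection*{Remark}
The local condition is necessary for (1), since otherwise all the periods vanish. The conditions on $p$ and on the residual representations enter only through Proposition \ref{thick}. The proof is not effective, and gives no value for $c$.

\end{document}
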